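# Gaussian Lifting and Archimedean Smooth Transfer for the Guo–Jacquet Relative Trace Formulae

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove smooth transfer for the Guo–Jacquet relative trace formulae for $\mathbb C/\mathbb R$. The result holds in every rank, for both quaternion algebras, in both directions, and for compactly supported as well as Schwartz functions. We first match one explicit pair of Gaussians. A Gaussian lifting argument then transfers all polynomial Gaussians, and a Bézout identity among invariant differential operators extends the transfer from this dense subspace to the whole Schwartz space. We also show that transfer commutes with the Fourier transform up to the factor $i^n$, and that regular orbital integrals are weakly dense in the equivariant tempered distributions.

## 1. Introduction

Let $G=\mathrm{GL}_{2n}(\mathbb R)$. Fix $\epsilon=\pm1$, and let $G'$ be the group of invertible complex matrices $\begin{pmatrix}a&b\\ \epsilon\bar b&\bar a\end{pmatrix}$ with blocks of size $n$. Thus $G'$ is isomorphic to $\mathrm{GL}_{2n}(\mathbb R)$ or to $\mathrm{GL}_n(\mathbb H)$. Conjugation by $\operatorname{diag}(1_n,-1_n)$ is an involution $\theta$ of both groups, with fixed subgroups $H=\mathrm{GL}_n(\mathbb R)^2$ and $H'=\mathrm{GL}_n(\mathbb C)$. These act by conjugation on
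$$S=\{g\theta(g)^{-1}:g\in G\},\qquad S'=\{g\theta(g)^{-1}:g\in G'\}.$$

Let $\mathcal B=\mathcal B_n$ be the space of real monic polynomials of degree $n$. A point $x=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ of $S$ or $S'$ has the invariant $p_x=\det(t-a)\in\mathcal B$. Call $p\in\mathcal B$ regular if its roots are simple and different from $\pm1$. The fibre of $S$ over a regular $p$ is one closed orbit, and the fibre of $S'$ is one closed orbit or is empty. The stabilizer is $T_p=(\mathbb R[t]/p)^\times$ in both cases. Put $\kappa(x)=\operatorname{sgn}\det b$ on $S$. For points $x\in S$ and $x'\in S'$ over $p$, the orbital integrals are
$$O(f)(p)=\int_{H/T_p}(\kappa f)(h\cdot x)\,dh,\qquad O(f')(p)=\int_{H'/T_p}f'(h\cdot x')\,dh.\tag{1.1}$$
The second is zero if $x'$ does not exist. The smooth transfer problem asks whether the equation $O(f)=O(f')$ can always be solved.

This comparison was introduced by Jacquet [Jac] for $n=1$, where it gives Waldspurger's theorem on toric periods. Guo [Guo] formulated the general case and proved the fundamental lemma for the unit element. C. Zhang [CZ] proved smooth transfer over $p$-adic fields. To our knowledge, the archimedean problem has remained open for $n\ge2$. The global results of Feigon–Martin–Whitehouse [FMW], for example, assume that the quadratic extension splits at infinity. For recent work on the trace formula itself, see Chaudouard–Li [CL].

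The closest archimedean results concern other comparisons. Aizenbud–Gourevitch [AG13] proved the transfer of Kloosterman integrals. For the Jacquet–Rallis comparison, Xue [Xue] obtained transfer on dense subspaces. Mihatsch–Sankaran–Yang [MSY1, MSY2] transferred polynomial Gaussians in that setting for definite hermitian spaces and in rank two.

**Theorem 1.1 (Main theorem).** *Let $n\ge1$ and $\epsilon=\pm1$, and let $\mathcal E$ denote either $C_c^\infty$ or the Schwartz space $\mathcal S$.*

*(i) For every $f'\in\mathcal E(S')$ there is $f\in\mathcal E(S)$ with $O(f)=O(f')$.*

*(ii) If $f\in\mathcal E(S)$ and $O(f)$ vanishes outside the image of $S'$, there is $f'\in\mathcal E(S')$ with $O(f)=O(f')$.*

*(iii) Put $\eta(h_1,h_2)=\operatorname{sgn}\det(h_1h_2)$. The distributions (1.1) span weakly dense subspaces of $\mathcal S^*(S)^{H,\eta}$ and $\mathcal S^*(S')^{H'}$.*

Integration over $H$ maps $\mathcal E(G)$ onto $\mathcal E(S)$, and likewise for $G'$. Hence (i) and (ii) are equivalent to their usual formulation in terms of double cosets.

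### 1.1. Reduction to the tangent spaces

The infinitesimal comparison is between
$$\mathfrak s=\mathfrak s_n=M_n(\mathbb R)^2,\qquad (h_1,h_2)(A,B)=(h_1Ah_2^{-1},h_2Bh_1^{-1}),$$
$$\mathfrak s'=\mathfrak s'_n=M_n(\mathbb C),\qquad h\cdot X=hX\bar h^{-1}.$$
Through $X\mapsto(X,\bar X)$, both are real forms of the representation $\mathbf s=M_n(\mathbb C)^2$ of $\mathbf H=\mathrm{GL}_n(\mathbb C)^2$. The invariant is now $\det(t-AB)$, and $\mathbb C[\mathbf s]^{\mathbf H}=\mathbb C[\mathcal B]$. The regular set $\mathcal B^{\rm reg}$ consists of the polynomials with simple nonzero roots. Such a polynomial comes from $\mathfrak s'$ exactly when it has no negative root. We write $\mathcal B^+$ for this union of components of $\mathcal B^{\rm reg}$.

Define orbital integrals by (1.1), with $\kappa(A,B)=\operatorname{sgn}\det A$, and put
$$\mathcal I=O(\mathcal S(\mathfrak s)),\qquad \mathcal I'=O(\mathcal S(\mathfrak s')),\qquad \mathcal I^+=\{\Phi\in\mathcal I:\Phi=0\text{ outside }\mathcal B^+\}.$$
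The form $\beta((A,B),(A',B'))=\operatorname{tr}(AB'+A'B)$ is real on both spaces. Let $\mathcal F$ be the Fourier transform with kernel $e^{2\pi i\beta}$ and self-dual measure.

**Theorem 1.2 (Infinitesimal transfer).**

*(i) One has $\mathcal I'=\mathcal I^+$.*

*(ii) The regular orbital integrals span weakly dense subspaces of $\mathcal S^*(\mathfrak s)^{H,\eta}$ and $\mathcal S^*(\mathfrak s')^{H'}$.*

*(iii) If $f\in\mathcal S(\mathfrak s)$, $f'\in\mathcal S(\mathfrak s')$ and $O(f)=O(f')$, then $O(\mathcal Ff)=i^nO(\mathcal Ff')$.*

### 1.2. Transfer of polynomial Gaussians

With the Hilbert–Schmidt norm, set
$$\gamma(A,B)=\det(A+B^t)\,e^{-\pi(|A|^2+|B|^2)},\qquad \gamma'(X)=e^{-2\pi|X|^2}.$$

**Theorem 1.3 (Gaussian transfer).**

*(i) There is $c>0$ such that $O(\gamma)=c\,O(\gamma')$.*

*(ii) Every polynomial multiple of $\gamma'$ has the same orbital integrals as some polynomial multiple of $e^{-\pi(|A|^2+|B|^2)}$.*

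### 1.3. Outline of the argument

Our starting point is the Gaussian lifting argument in Ge's proof of van Dijk's conjecture [Ge, §2], which also appears in Li–Xiao–Yu [LXY, §3]. On polynomial Gaussians, a differential operator is multiplication by its symbol plus terms of lower degree. An invariant-theoretic statement about symbols therefore lifts to an exact statement by a finite geometric sum. Hermite density then passes to the Schwartz space.

In those papers the symbols are moment coordinates, and the conclusion is a vanishing theorem. We use the symbols of invariant differential operators instead, and conclude that $\gamma'$ generates a dense subspace of the coinvariants. These operators have the same radial parts on $\mathfrak s$ and $\mathfrak s'$. Thus Theorem 1.3(i) gives transfer, together with Fourier compatibility, on a dense subspace. The ideas of matching Gaussians and of propagating a transfer by differential operators occur in the Jacquet–Rallis setting in [WZ21, §12] and [MSY1, MSY2].

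It remains to compare the two quotient topologies on this subspace. Induction on $n$ compares them after multiplication by an invariant polynomial vanishing to high order on the nilpotent cone. Fourier compatibility gives the same comparison after applying a high power of the Laplacian. Proposition 4.1 writes the identity operator as a sum of terms of these two kinds.

The combination of descent, Fourier transform and an uncertainty principle goes back to Waldspurger [Wal], and is used in [WZ14, CZ, AG13, Xue]. The proof of Proposition 4.1 is the $\mathfrak{sl}_2$ argument of Harish-Chandra and Sekiguchi [Sek], in a $D$-module form close to that of Levasseur–Stafford [LS].

### 1.4. Conventions

Each $T_p$ is a product of copies of $\mathbb R^\times$ and $\mathbb C^\times$. On both sides it carries the product of fixed Haar measures on these two groups. On primed spaces we put $\kappa=\eta=1$.

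Let $Y$ be one of our spaces. For an open subset $U$ of the base, $Y_U$ is its inverse image. Functions on the base act on functions on $Y$ by pullback and multiplication. Let $\mathcal Z=\mathcal Z(Y)$ be the closed span in $\mathcal S(Y)$ of the functions $h\cdot f-\eta(h)f$. Orbital integrals over closed orbits are tempered, so $\mathcal Z\subset\ker O$. By the Hahn–Banach theorem, weak density is equivalent to $\ker O=\mathcal Z$. Spaces of orbital integrals carry their quotient Fréchet topologies, for which point evaluations are continuous.

We use four standard facts about Schwartz functions on Nash manifolds: extension by zero, tempered partitions of unity [AG08], Frobenius descent [AG09, §2.5], and surjectivity of integration along the fibres of a surjective Nash submersion [AG09, Theorem B.2.4].

### 1.5. Organization of the paper

Section 2 treats descent and radial parts. Section 3 proves Theorem 1.3, using a rank-two calculation from Appendix A. Section 4, which is independent of Section 3, contains the analysis at the nilpotent cone. Section 5 combines these results to prove Theorems 1.2 and 1.1.

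## 2. Orbital integrals and descent

### 2.1. Block decompositions

For $n=n_1+n_2$, let $M\subset H$ and $M'\subset H'$ be the block-diagonal subgroups.

**Lemma 2.1.** *(i) Let $U_i\subset\mathcal B_{n_i}$ be open semialgebraic sets whose members have their roots in two disjoint subsets of $\mathbb C$, and put $U=U_1U_2\simeq U_1\times U_2$. Then*
$$\mathfrak s_U\simeq H\times_M(\mathfrak s_{n_1}\times\mathfrak s_{n_2})_{U_1\times U_2},$$
*and likewise for $\mathfrak s'$.*

*(ii) There is a finite open semialgebraic cover of $\mathcal B$ by sets $U$ for which*
$$S_U\simeq H\times_M(\mathfrak s_{n_1}\times\mathfrak s_{n_2})_V,\qquad S'_U\simeq H'\times_{M'}(\mathfrak s'_{n_1}\times\mathfrak s'_{n_2})_V.$$
*Both isomorphisms lie over the same Nash isomorphism of $U$ with an open set $V\subset\mathcal B_{n_1}\times\mathcal B_{n_2}$.*

*In both parts, regular points and stabilizers correspond, and the factors $\kappa$ agree up to a locally constant sign on the base.*

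*Proof.* For (i), identify $(A,B)$ with $\xi=\begin{pmatrix}0&A\\B&0\end{pmatrix}$. The two diagonal blocks of $\xi^2$ have the same characteristic polynomial $p_1p_2$. The spectral projector belonging to $p_1$ is a real polynomial in $\xi^2$ whose coefficients are Nash functions on $U$. It commutes with $\xi$ and has rank $(n_1,n_1)$. The group acts transitively on such projectors, with stabilizer $M$ or $M'$. This proves (i).

For (ii), fix $n+1$ numbers $r\in(-1,1)$. Cover $\mathcal B$ by the sets of polynomials having $n_1$ roots with real part less than $r$ and $n_2$ roots with real part greater than $r$. The matrix $(x+x^{-1})/2=\operatorname{diag}(a,d)$ commutes with $x$. Its blocks have the same characteristic polynomial, because $ab=bd$ and $b$ is generically invertible. As before, its spectral projectors decompose $x$ into two blocks. The first has no eigenvalue $1$, and the second has no eigenvalue $-1$.

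The Cayley maps
$$\xi\longmapsto\pm(1+\xi)(1-\xi)^{-1},\qquad \det(1-AB)\ne0,$$
parametrize the solutions of $\theta(x)=x^{-1}$ without eigenvalue $\mp1$. They take values in the symmetric space, since $1-\xi=\theta(1+\xi)$ and since each of $G,G'$ contains an element $w$ with $\theta(w)=-w$. In these coordinates,
$$a=\pm(1+AB)(1-AB)^{-1},\qquad b=\pm2A(1-BA)^{-1}.$$
This gives the remaining assertions. For $\epsilon=-1$, compose with $(A,B)\mapsto(A,-B)$. ∎

**Lemma 2.2.** *Let $Y$ be $\mathfrak s$, $\mathfrak s'$, $S$ or $S'$, and let $\psi\in C_c^\infty(\mathcal B)$. Then $\psi\,\mathcal S(Y)\subset C_c^\infty(Y)+\mathcal Z$.*

*Proof.* We first show that one compact set meets every orbit over $\operatorname{supp}\psi$. In the linear cases, a vector $\xi$ of minimal norm in an orbit closure satisfies $[\xi,\xi^*]=0$, because this commutator belongs to the acting Lie algebra. Thus $\xi$ is normal, and $|\xi|^2$ is twice the sum of the absolute values of the roots of its invariant. This is bounded over $\operatorname{supp}\psi$. Lemma 2.1(ii) gives the claim for $S$ and $S'$.

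Write $H$ for the acting group, and choose a relatively compact open semialgebraic set $W\subset Y$ meeting all these orbits. For $f\in\mathcal S(Y)$ we have $\psi f\in\mathcal S(HW)$. Hence
$$(\psi f)(x)=\int_HF(h,h^{-1}x)\,dh$$
for some $F\in\mathcal S(H\times W)$. Modulo $\mathcal Z$, this equals $\int_H\eta(h)F(h,x)\,dh$, which is supported in $\overline W$. ∎

### 2.2. Products and localization

Consider pairs $(Y,Y')$ obtained from $(\mathfrak s,\mathfrak s')$ and $(S,S')$ by taking products and restricting over open semialgebraic sets. Call such a pair *matched* if the following two conditions hold.

- $\ker O=\mathcal Z$ on both spaces.
- $O(\mathcal S(Y'))$ consists exactly of the elements of $O(\mathcal S(Y))$ that vanish outside the image of $Y'$.

**Lemma 2.3.** *The property of being matched is preserved by (a) products, (b) restriction over an open semialgebraic set, (c) gluing over a finite open semialgebraic cover, and (d) the inductions in Lemma 2.1.*

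*Proof.* (a) Completed tensor products of nuclear Fréchet spaces are exact. Hence $\mathcal S(Y_1\times Y_2)/\mathcal Z=\mathcal I_1\widehat\otimes\mathcal I_2$, where $\mathcal I_j=O(\mathcal S(Y_j))$. Its elements are the separately weakly continuous bilinear forms on $\mathcal I_1^*\times\mathcal I_2^*$. Point evaluations span a weakly dense subspace of each dual, so such a form is determined by its orbital integrals. The primed side is identical.

The evaluations outside the image of $Y_j'$ span a weakly dense subspace of the annihilator of $\mathcal I'_j=O(\mathcal S(Y'_j))$. The vanishing condition therefore defines $\mathcal I_1'\widehat\otimes\mathcal I_2'$. Here the two topologies on $\mathcal I'_j$ agree by the closed graph theorem.

(b) Let $V$ be open and semialgebraic. We claim that every $f\in\mathcal S(Y_V)$ has the form $\psi f_1$, with $f_1\in\mathcal S(Y_V)$ and with $\psi\in\mathcal S(V)$ nowhere zero. Choose a closed Nash embedding $\iota$ of $V$ in a Euclidean space, and put $\ell=1+|\iota|^2$. Choose $c_k>0$ so small that $f_1=\sum c_k\ell^kf$ converges in $\mathcal S(Y_V)$ and $(k+1)c_{k+1}\le c_k$. On $[0,\infty)$, all derivatives of $g(t)=\sum c_kt^k$ are bounded by $g$. Hence $\psi=1/g(\ell)$ is Schwartz, which proves the claim. The same argument applies to $Y'$.

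The functions $O(f)$ and $O(f_1)$ have the same zeros. Multiplication by $\psi$ is a continuous equivariant map $\mathcal S(Y)\to\mathcal S(Y_V)$, and likewise for $Y'$. So if $f_2$ is a transfer of $f_1$, then $\psi f_2$ is a transfer of $f$ over $V$. If $O(f)=0$, then $f_1\in\mathcal Z(Y)$, and hence $f\in\mathcal Z(Y_V)$.

(c) Use a tempered partition of unity on the base.

(d) Let $Y=H\times_MY_0$. Attach to $F\in\mathcal S(H\times Y_0)$ the functions
$$f[h,y]=\int_MF(hm^{-1},my)\,dm,\qquad f_0(y)=\int_H\eta(h)F(h,y)\,dh.$$
Both assignments are surjective, and $O(f)=O(f_0)$. By Frobenius descent, $f_0\in\mathcal Z(Y_0)$ implies $f\in\mathcal Z(Y)$. The primed side is identical. ∎

### 2.3. The invertible locus

For $\psi\in C_c^\infty(\mathcal B)$, consider the inclusions
$$\psi\,\mathcal I'\subset\mathcal I^+,\qquad \psi\,\mathcal I^+\subset\mathcal I',\qquad \psi\ker O\subset\mathcal Z\ \text{ on }\mathfrak s\text{ and on }\mathfrak s'.\tag{2.1}$$

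**Lemma 2.4.** *The inclusions (2.1) hold if $\psi$ is supported in $\{p:p(0)\ne0\}$.*

*Proof.* By Lemma 2.2 we may use compactly supported test functions. Over this set, $O(f)$ is the ordinary orbital integral on $\mathrm{GL}_n(\mathbb R)$ of
$$g\longmapsto\int_{\mathrm{GL}_n(\mathbb R)}f(a,a^{-1}g)\operatorname{sgn}\det a\,da,\tag{2.2}$$
and $O(f')$ is a twisted orbital integral on $\mathrm{GL}_n(\mathbb C)$. The lemma thus consists of the known transfer and density theorems for real base change; compare [AC, Chapter 1, §7]. We recall how they follow from Bouaziz's theorem [Bou].

That theorem concerns a real reductive Lie algebra and has two parts. First, the normalized orbital integrals of test functions are exactly the smooth invariant functions on the regular set which, on each Cartan subalgebra, have bounded support and bounded derivatives and satisfy Harish-Chandra's jump relations. Second, every invariant distribution factors through orbital integrals.

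Near a polynomial $p$, semisimple descent replaces our two actions by the adjoint actions of the centralizer and of the twisted centralizer. A positive root of multiplicity $k$ contributes $\mathfrak{gl}_k(\mathbb R)$ to both, and a pair of nonreal roots contributes $\mathfrak{gl}_k(\mathbb C)$ to both. If some negative root has odd multiplicity, then $\mathcal I^+$ and $\mathcal I'$ both vanish near $p$.

A negative root of multiplicity $2k$ contributes $\mathfrak{gl}_{2k}(\mathbb R)$ and $\mathfrak{gl}_k(\mathbb H)$, respectively. The latter has the single Cartan class $\mathbb C^k$ and no jumps. The condition defining $\mathcal I^+$ is vanishing on all other Cartan classes of $\mathfrak{gl}_{2k}(\mathbb R)$, which makes the jumps on $\mathbb C^k$ zero. The two real Weyl groups of $\mathbb C^k$ coincide. Bouaziz's descriptions therefore agree, which gives the first two inclusions. The second part of his theorem gives the third. ∎

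### 2.4. Radial parts

Let $\mathcal D$ be the Weyl algebra of $\mathbf s$, and put $\mathbb D=\mathcal D^{\mathbf H}$. This algebra acts on $\mathcal S(\mathfrak s)$ and on $\mathcal S(\mathfrak s')$. Conjugation by $\mathcal F$ induces the same automorphism of $\mathbb D$ on both real forms, since it is determined by the complex form $\beta$.

**Lemma 2.5.** *For each $D\in\mathbb D$ there is a differential operator $r(D)$ on $\mathcal B^{\rm reg}$ such that $O(Df)=r(D)O(f)$ on both $\mathfrak s$ and $\mathfrak s'$.*

*Proof.* The transpose ${}^tD$ preserves $\mathbb C[\mathbf s]^{\mathbf H}$ and induces a differential operator $\delta$ on $\mathcal B$. The identity ${}^tD(u(p_x))=(\delta u)(p_x)$ involves only finite jets, so it holds for smooth $u$ on either real form.

For $u\in C_c^\infty(\mathcal B^{\rm reg})$, the Weyl integration formula reads
$$\int\kappa(x)f(x)u(p_x)\,dx=\int O(f)(p)\,u(p)\,w(p)\,dp.$$
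Up to a locally constant factor, $w$ is the absolute value of an algebraic Jacobian that depends only on $(\mathbf H,\mathbf s)$. Explicitly, it is $|\operatorname{disc}p|^{1/2}$. Integration by parts gives $r(D)=w^{-1}\circ{}^t\delta\circ w$ in both cases. ∎

Thus $\mathbb D$ acts continuously and compatibly on $\mathcal I$, $\mathcal I^+$ and $\mathcal I'$.

## 3. Gaussian transfer

### 3.1. The basic pair

*Proof of Theorem 1.3(i).* We argue by induction on $n$. For $n=1$ and $p=t-x$,
$$O(\gamma)(p)=2e^{-2\pi x}\int_0^\infty\Big(1+\frac x{a^2}\Big)e^{-\pi(a-x/a)^2}\,da.$$
The substitution $a\mapsto a-x/a$ gives $2e^{-2\pi x}$ for $x>0$, and $0$ for $x<0$. This is a positive multiple of $O(\gamma')$.

Now let $p=p_1p_2$ be regular, with $n_i=\deg p_i>0$. Choose a block-diagonal point over $p$, with blocks $(A_i,B_i)$. We use the Iwasawa decomposition for the upper block-triangular parabolic subgroup. Both $\kappa\gamma$ and $\gamma'$ are invariant under the respective maximal compact subgroups. The unipotent radical produces the upper right blocks
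$$(A_{12},B_{12})=(uA_2-A_1u',\ u'B_2-B_1u).$$
This linear map of $(u,u')$ has determinant $\pm\operatorname{Res}(p_1,p_2)$. The corresponding map for $\mathfrak s'$ is a real form of it and has the same determinant.

The polynomial $\det(A+B^t)$ has degree at most one in each entry of $A_{12}$ and $B_{12}$. Gaussian integration therefore replaces these entries by zero. We obtain
$$|\operatorname{Res}(p_1,p_2)|\,O(\gamma_n)(p)=C\,O(\gamma_{n_1})(p_1)\,O(\gamma_{n_2})(p_2),$$
where $C>0$ depends only on $(n_1,n_2)$. The same formula holds for $\gamma'$ with another constant.

By induction, $O(\gamma)=c\,O(\gamma')$ on the polynomials having a factorization of type $(n_1,n_2)$. Evaluation at a polynomial with $n$ positive roots shows that $c$ does not depend on the type. This treats every $p$ except the irreducible quadratics.

Let $n=2$, and let $p$ have roots $\rho e^{\pm i\varphi}$ with $0<\varphi<\pi$. By Appendix A, both $O(\gamma)(p)$ and $O(\gamma')(p)$ are constant multiples of
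$$J(\rho,\varphi)=\frac1\lambda\int_{\mathbb R}\frac{e^{-\lambda\cosh v}}{\cosh v-\cos\varphi}\,dv,\qquad\lambda=4\pi\rho.\tag{3.1}$$
Hence $\Psi=O(\gamma)-c\,O(\gamma')$ vanishes on the split set and equals $c_1J$ on the elliptic set, for some constant $c_1$.

By Lemmas 2.2 and 2.4, $\Psi$ agrees near $(t-1)^2$ with the orbital integral of a test function on $\mathrm{GL}_2(\mathbb R)$. At the identity, the normalized split and elliptic orbital integrals tend to nonzero multiples of the same regular unipotent orbital integral. Therefore $c_1\sin\varphi\,J(1,\varphi)\to0$ as $\varphi\to0$. Since $\sin\varphi\,J\to2\pi e^{-\lambda}/\lambda$, we get $c_1=0$. ∎

### 3.2. Lifting to polynomial Gaussians

**Proposition 3.1 (Gaussian lifting).** *For every $Q\in\mathbb C[X,\bar X]$ there is $D\in\mathbb D$ with $Q\gamma'-D\gamma'\in\mathcal Z$. Consequently $\mathbb D\gamma'+\mathcal Z$ is dense in $\mathcal S(\mathfrak s')$.*

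*Proof.* Averaging over $\mathrm U(n)$ changes $Q\gamma'$ by an element of $\mathcal Z$, so we may assume that $Q$ is $\mathrm U(n)$-invariant. This group acts by $X\mapsto kXk^t$ and $\bar X\mapsto k^{-t}\bar Xk^{-1}$. By the first fundamental theorem for $\mathrm{GL}_n$, its invariants are spanned by products of the traces
$$\operatorname{tr}(X_1Y_1\cdots X_lY_l),\qquad X_j\in\{X,X^t\},\quad Y_j\in\{\bar X,\bar X^t\}.$$
Choose a basis consisting of such products.

Introduce the matrices of operators
$$\hat A_{ij}=-\frac1{2\pi}\frac\partial{\partial B_{ji}},\qquad \hat B_{ij}=-\frac1{2\pi}\frac\partial{\partial A_{ji}}.$$
Under $\mathbf H$ they transform like $A$ and $B$. Replacing $X,X^t,\bar X,\bar X^t$ by $A,\hat A,B,\hat B$ in each basis element therefore defines a linear map
$$\sigma:\mathbb C[X,\bar X]^{\mathrm U(n)}\to\mathbb D.$$

On $\mathfrak s'$ we have $(A,B)=(X,\bar X)$ and $\gamma'=\exp(-2\pi\sum A_{ij}B_{ij})$. Thus
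$$\gamma'^{-1}\circ\hat A\circ\gamma'=X^t+\hat A,\qquad \gamma'^{-1}\circ\hat B\circ\gamma'=\bar X^t+\hat B.$$
It follows that $\sigma(Q)\gamma'=(Q+LQ)\gamma'$, where $L$ preserves the invariants and strictly lowers the degree. The finite sum
$$D=\sigma\Big(\sum_{j\ge0}(-L)^jQ\Big)$$
then satisfies $D\gamma'=Q\gamma'$. The last assertion follows from the density of Hermite functions. ∎

*Proof of Theorem 1.3(ii).* With $D$ as above, Lemma 2.5 and part (i) give $O(Q\gamma')=c^{-1}O(D\gamma)$. ∎

Put $\mathcal G=O(\mathbb D\gamma')=O(\mathbb D\gamma)$. This space is contained in $\mathcal I^+\cap\mathcal I'$ and is dense in $\mathcal I'$.

On $\mathfrak s$, the transform $\mathcal F$ is the Euclidean Fourier transform followed by $(A,B)\mapsto(B^t,A^t)$. The polynomial $\det(A+B^t)$ is harmonic of degree $n$ and is fixed by this substitution. On $\mathfrak s'$, the transform is the Euclidean one for the quadratic form $2|X|^2$, followed by $X\mapsto X^t$. Hecke's identity gives
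$$\mathcal F\gamma=i^n\gamma,\qquad\mathcal F\gamma'=\gamma'.\tag{3.2}$$

## 4. The nilpotent cone

Let $o=t^n\in\mathcal B$, and let $\mathfrak m\subset\mathbb C[\mathcal B]$ be its maximal ideal. The fibre of $\mathbf s$ over $o$ is the nilpotent cone $\mathcal N$, which is a finite union of $\mathbf H$-orbits. We regard $\mathfrak h=\operatorname{Lie}\mathbf H$ as a space of vector fields on $\mathbf s$.

Let $\mathrm{Eu}$ be the Euler field, and put
$$q=\operatorname{tr}AB,\qquad\Delta=\sum_{i,j}\frac{\partial^2}{\partial A_{ij}\partial B_{ji}},\qquad \mathsf h=\mathrm{Eu}+n^2.$$
Then $(q,\mathsf h,-\Delta)$ is an $\mathfrak{sl}_2$-triple in $\mathbb D$, and $\mathcal F\Delta=-4\pi^2q\mathcal F$.

### 4.1. A Bézout identity

For $e\in\mathcal N$, choose an $\mathfrak{sl}_2$-triple $(e,d,e^-)$ with $d\in\mathfrak h$ and $e^-\in\mathbf s$. Let $-\lambda_j\le0$ be the weights of $d$ on the centralizer $\mathbf s^{e^-}$. We use the inequality
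$$\sum_j(\lambda_j+2)>\dim\mathbf s=2n^2.\tag{4.1}$$
It is due to Sekiguchi [Sek, Theorem 6.3]; see also [JR, Lemma 3.1]. A verification for every $e\in\mathcal N$ is given in [Ge, Appendix A.2].

**Proposition 4.1.** *Let $N\ge1$ and $0\ne P\in\mathbb C[t]$. There are $u_j\in\mathfrak m^N$ and $D_0,D_j\in\mathbb D$ such that*
$$1\equiv\sum_ju_jD_j+P(\Delta)D_0\pmod{\mathfrak h\mathcal D}.\tag{4.2}$$

*Proof.* Consider the left module
$$\mathcal M=\mathcal D/(\mathcal D\mathfrak h+\mathcal D\mathfrak m^N+\mathcal DP(\Delta)).$$
It is supported on $\mathcal N$. Let $W\subset\mathcal M$ be the subspace killed by $\mathfrak h$, which is stable under $\mathbb D$. We claim that every $v\in W$ is killed by a polynomial in $\mathsf h$ with negative real roots.

The support of $v$ is a union of orbits. Choose an orbit $\mathbf He$ that is open in it, and pull $\mathcal M$ back along
$$\mathbf H\times\mathbf s^{e^-}\to\mathbf s,\qquad(h,s)\mapsto h(e+s).$$
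This map is smooth at $(1,0)$. The section $\tilde v=1\otimes v$ is killed by all vector fields along $\mathbf H$. Near $(1,0)$ it is supported on $s=0$, so it is killed there by all monomials $s^\alpha$ of some degree $k$. Here the $s_j$ are weight coordinates on $\mathbf s^{e^-}$.

Up to a vector field along $\mathbf H$, the Euler field lifts to $E_w=\sum w_js_j\partial_j$, where $w_j=1+\lambda_j/2$. For $|\alpha|=k-1$,
$$s^\alpha\Big(E_w+\sum_jw_j+w\cdot\alpha\Big)\tilde v=\sum_jw_j\partial_js_js^\alpha\tilde v=0.$$
Applying the product of these linear factors over $|\alpha|=k-1$ thus lowers $k$ by one. Repeating this, we find a polynomial $b$ such that $1\otimes b(\mathsf h)v$ vanishes near $(1,0)$. The roots of $b$ have the form $n^2-\sum w_j-w\cdot\alpha$, and they are negative by (4.1).

By faithful flatness, $b(\mathsf h)v$ vanishes near $e$. It belongs to $W$, and its support contains fewer orbits than that of $v$. The claim follows by induction.

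Thus $W$ is a sum of generalized $\mathsf h$-eigenspaces with negative eigenvalues, and $q$ is locally nilpotent on $W$. If $\ker\Delta\cap W$ were nonzero, it would contain an $\mathsf h$-eigenvector. That vector would generate a finite-dimensional $\mathfrak{sl}_2$-module, which has a nonnegative weight. Hence $\Delta$ is injective on $W$. Inspecting components of lowest weight shows that $P(\Delta)$ is also injective on $W$.

The generator of $\mathcal M$ lies in $W$ and is killed by $P(\Delta)$, so it is zero. Transposition gives (4.2) with coefficients in $\mathcal D$. Applying the Reynolds operator makes the coefficients invariant. ∎

On either real form, $\mathfrak h\mathcal S\subset\mathcal Z$. Thus (4.2) may be applied to any Schwartz function modulo $\mathcal Z$.

### 4.2. Dyadic cutoffs

Scalar multiplication by $\tau>0$ induces an action on $\mathcal B$ with weights $2,4,\dots,2n$. Write $\psi_\tau(p)=\psi(\tau^{-1}\cdot p)$. On $\mathfrak s$ and $\mathfrak s'$ we use the norms
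$$\nu_k(f)=\sup_{x,\ |\alpha|\le k}(1+|x|)^k|\partial^\alpha f(x)|.$$
The same symbols denote the quotient seminorms on $\mathcal I$ and $\mathcal I'$.

Fix $\phi\in C_c^\infty(\mathcal B\setminus\{o\})$ with $\sum_{j\in\mathbb Z}\phi_{2^j}=1$ outside $o$. One may take $\phi=\chi_2-\chi_1$, where $\chi\in C_c^\infty(\mathcal B)$ equals one near $o$.

**Lemma 4.2.** *Let $\psi\in C_c^\infty(\mathcal B\setminus\{o\})$, $N>nk$ and $u\in\mathfrak m^N$. There is a continuous seminorm $\nu$ such that, for all $f\in\mathcal S$ and $\tau>0$,*
$$\nu_k(\psi_\tau uf)\le\min(\tau,\tau^{-1})^{2(N-nk)}\,\nu(f).$$
*Moreover, $\sum_j\phi_{2^j}uf$ converges to $uf$ in the norm $\nu_k$.*

*Proof.* For a function $g$ on $\mathcal B$, the chain rule gives $\nu_k(gf)\le C\|g\|_{C^k}\,\nu_{2nk}(f)$. For $\tau\le1$, rescaling gives $\|\psi_\tau u\|_{C^k}\le C\tau^{2N-2nk}$. For $\tau\ge1$, the norms $\|\psi_\tau\|_{C^k}$ are bounded, and $|x|\ge C^{-1}\tau$ over the support of $\psi_\tau$. In that range the estimate follows from the rapid decrease of $uf$.

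The series therefore converges absolutely in $\nu_k$. Its pointwise sum is $uf$, because $u(o)=0$. ∎

### 4.3. Removing the nilpotent cone

**Proposition 4.3.** *On $\mathfrak s$ or $\mathfrak s'$, let $\Omega\subset\mathcal B^{\rm reg}$ be open, and put $E=\{f\in\mathcal S:O(f)|_\Omega=0\}$. Let $E_0\subset E$ be a closed $\mathcal F$-stable subspace. Suppose that $E_0$ contains $\mathcal Z$, and contains $\psi E$ for every $\psi\in C_c^\infty(\mathcal B\setminus\{o\})$. Then $E_0=E$.*

*Proof.* By Lemma 2.5, $E$ is $\mathbb D$-stable. Let $T$ be a tempered distribution vanishing on $E_0$. It is continuous for some $\nu_k$, so Lemma 4.2 shows that
$$T(\mathfrak m^NE)=0\quad\text{for large }N.\tag{4.3}$$
For any nonzero polynomial $P$, Proposition 4.1 then gives
$$T(P(\Delta)E)=0\ \Longrightarrow\ T(E)=0.\tag{4.4}$$

First take $T(f)=O(\mathcal Ff)(p)$ with $p\in\Omega$. This distribution vanishes on $E_0$ and on the image of $\Delta+4\pi^2q(p)$. By (4.4) it vanishes on $E$. Hence $\mathcal FE\subset E$.

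Now let $T$ be any tempered distribution vanishing on $E_0$. Then $T\circ\mathcal F^{-1}$ also vanishes on $E_0$, so it vanishes on $q^NE$ for large $N$, by (4.3). Since $\Delta^NE\subset\mathcal F^{-1}(q^NE)$, we get $T(\Delta^NE)=0$. Thus $T(E)=0$ by (4.4), and the Hahn–Banach theorem gives $E_0=E$. ∎

## 5. Smooth transfer and density

### 5.1. The inductive estimate

We prove Theorem 1.2 by induction on $n$. Assume that it holds in all smaller ranks.

A polynomial $p\ne o$ either satisfies $p(0)\neq0$, or has the form $t^mp_2$ with $0<m<n$ and $p_2(0)\ne0$. In the first case Lemma 2.4 applies near $p$. In the second, Lemmas 2.1(i) and 2.3 show that $(\mathfrak s_U,\mathfrak s'_U)$ is matched for some neighbourhood $U$ of $p$. By a partition of unity,
$$\text{(2.1) holds for every }\psi\in C_c^\infty(\mathcal B\setminus\{o\}).\tag{5.1}$$
For $n=1$ only the first case occurs, so the induction needs no separate base case.

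**Lemma 5.1.** *Let $(\mathcal J_1,\mathcal J_2)$ be $(\mathcal I',\mathcal I^+)$ or $(\mathcal I^+,\mathcal I')$, and let $\nu$ be a continuous seminorm on $\mathcal J_2$. For all large $N$ and all $u\in\mathfrak m^N$, the seminorm $\Phi\mapsto\nu(u\Phi)$ on $\mathcal J_1\cap\mathcal J_2$ is continuous for the topology of $\mathcal J_1$.*

*Proof.* Let $\nu_k^{(i)}$ denote the standard seminorms on $\mathcal J_i$. We may take $\nu=\nu_k^{(2)}$. By (5.1) and the closed graph theorem, multiplication by $\phi$ is continuous from $\mathcal J_1$ to $\mathcal J_2$. Hence $\nu^{(2)}_k(\phi\Phi)\le C\nu^{(1)}_l(\Phi)$ for some $l\ge k$.

On both sides, dilation of test functions induces the same operator $\Phi\mapsto\Phi_\tau$. It increases $\nu_k$ by a factor of at most $\max(\tau,\tau^{-1})^k$. Therefore
$$\nu_k^{(2)}(\phi_\tau\Phi)\le C\max(\tau,\tau^{-1})^{2l}\,\nu_l^{(1)}(\Phi).$$

Choose $\psi\in C_c^\infty(\mathcal B\setminus\{o\})$ equal to one on $\operatorname{supp}\phi$, and apply this inequality to $\psi_\tau u\Phi$. If $N>(n+1)l$, Lemma 4.2 gives
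$$\nu_k^{(2)}(\phi_\tau u\Phi)\le\min(\tau,\tau^{-1})^2\,\nu'(\Phi)$$
for a continuous seminorm $\nu'$ on $\mathcal J_1$. Since $\Phi$ also belongs to $\mathcal J_2$, the series $\sum_j\phi_{2^j}u\Phi$ converges to $u\Phi$ in $\nu_k^{(2)}$. Summing over $\tau=2^j$ proves the lemma. ∎

### 5.2. The tangent spaces

*Proof of Theorem 1.2.* On each real form, apply Proposition 4.3 with $\Omega=\mathcal B^{\rm reg}$ and $E_0=\mathcal Z$. Its hypothesis holds by (5.1). We obtain $\ker O=\mathcal Z$, which is (ii).

The Fourier transform preserves $\mathcal Z$, so it now acts on orbital integrals. Let $\mathcal F^+$ be the topological automorphism of $\mathcal I$ induced by $i^{-n}\mathcal F$. Let $\mathcal F'$ be the one of $\mathcal I'$ induced by $\mathcal F$. By (3.2), both fix $O(\gamma)=c\,O(\gamma')$. They also induce the same automorphism of $\mathbb D$. Hence they preserve $\mathcal G$ and agree on it. Denote their common restriction by $\mathcal F_0$. Both $\mathcal F_0$ and its inverse are continuous for each of the two topologies on $\mathcal G$.

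We show that these two topologies coincide. Let $\mathcal J_1$, $\mathcal J_2$ and $\nu$ be as in Lemma 5.1. On $\mathcal G$, the seminorm $\nu\circ\mathcal F_0^{-1}$ is dominated by a continuous seminorm $\tilde\nu$ on $\mathcal J_2$. Choose $N$ large enough for both $\nu$ and $\tilde\nu$, and apply (4.2) with $P(t)=t^N$. For $\Phi\in\mathcal G$ this gives
$$\nu(\Phi)\le\sum_j\nu(u_jD_j\Phi)+(4\pi^2)^N\,\tilde\nu\big(q^N\mathcal F_0D_0\Phi\big).$$
By Lemma 5.1, every term on the right is continuous for the topology of $\mathcal J_1$. This holds for both choices of $(\mathcal J_1,\mathcal J_2)$, so the topologies coincide.

A sequence in $\mathcal G$ is therefore Cauchy in $\mathcal I^+$ exactly when it is Cauchy in $\mathcal I'$. Its two limits are the same function, because point evaluations are continuous. Since $\mathcal G$ is dense in $\mathcal I'$, it follows that $\mathcal I'$ is the closure of $\mathcal G$ in $\mathcal I^+$. By continuity, $\mathcal F^+=\mathcal F'$ on $\mathcal I'$, which is (iii).

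Finally, apply Proposition 4.3 on $\mathfrak s$, with $\Omega=\mathcal B^{\rm reg}\setminus\mathcal B^+$ and $E_0=O^{-1}(\mathcal I')$. We have just shown that $E_0$ is a closed $\mathcal F$-stable subspace of $E=O^{-1}(\mathcal I^+)$. It contains $\mathcal Z$, and it contains $\psi E$ by (5.1). Hence $\mathcal I'=\mathcal I^+$. This proves (i) and completes the induction. ∎

### 5.3. The symmetric spaces

*Proof of Theorem 1.1.* By Theorem 1.2, $(\mathfrak s_m,\mathfrak s'_m)$ is matched for every $m$. Lemmas 2.1(ii) and 2.3 show that $(S,S')$ is matched. This proves (iii), and it proves (i) and (ii) for Schwartz functions.

Suppose that the given function has compact support. Choose $\psi\in C_c^\infty(\mathcal B)$ equal to one on the image of that support. If $g$ is a Schwartz transfer, then so is $\psi g$. By Lemma 2.2, $\psi g$ has the same orbital integrals as a compactly supported function. ∎

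## Appendix A. The elliptic Gaussian integrals

Let $n=2$, let $p$ have roots $\rho e^{\pm i\varphi}$, and put $\lambda=4\pi\rho$. The sign $\doteq$ denotes equality up to a positive constant independent of $\rho$ and $\varphi$. We show that both orbital integrals are multiples of the function $J$ in (3.1).

### A.1. The twisted side

Take $X=\sqrt\rho\begin{pmatrix}0&e^{i\varphi/2}\\e^{-i\varphi/2}&0\end{pmatrix}$. The norm of $hX\bar h^{-1}$ depends only on $Q=h^*h/|\det h|$. Write
$$Q=\begin{pmatrix}e^{v/2}\sqrt{1+|\zeta|^2}&\zeta\\\bar\zeta&e^{-v/2}\sqrt{1+|\zeta|^2}\end{pmatrix}.$$
The invariant measure is $dv\,d\zeta$, and
$$|hX\bar h^{-1}|^2=\operatorname{tr}(X^*QX\bar Q^{-1})=2\rho\big(\cosh v+|\zeta|^2(\cosh v-\cos\varphi)\big).$$
Integration over $\zeta\in\mathbb C$ gives $O(\gamma')(p)\doteq J(\rho,\varphi)$.

### A.2. The linear side

Let $\Gamma$ be the function (2.2) attached to $\gamma$. Let $g=\rho g_0$, with $\det g_0=1$ and $\operatorname{tr}g_0=2\cos\varphi$. Substitute $aa^t=\rho e^vQ$, where $Q$ is positive definite of determinant one. Then
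$$\Gamma(g)\doteq\rho\iint\big(2\cosh v+\operatorname{tr}(Qg_0^{-1})\big)e^{-\pi\rho\operatorname{tr}(QW)}\,dQ\,dv,\qquad W=e^v1_2+e^{-v}(g_0g_0^t)^{-1}.$$

Put $F(x)=e^{-x}/x$. Polar coordinates on the hyperbolic plane give
$$\int e^{-\pi\rho\operatorname{tr}(QW)}\,dQ=2\pi F\big(2\pi\rho\sqrt{\det W}\big).\tag{A.1}$$
For our matrix $W$,
$$\det W=4R^2,\qquad R^2=\sinh^2v+\tfrac14(2+|g_0|^2),\qquad\operatorname{tr}(\operatorname{adj}(W)g_0^{-1})=4\cosh v\cos\varphi.$$
Differentiate (A.1) with respect to $W$ in the direction of the symmetric part of $g_0^{-1}$. With $y=\sinh v$, we obtain
$$\Gamma(g)\doteq\lambda\int_{\mathbb R}\Big(F(\lambda R)-\frac{\cos\varphi}RF'(\lambda R)\Big)\,dy.$$

The function $\Gamma$ is invariant under conjugation by $\mathrm O(2)$. Its orbital integral is therefore computed by conjugating the rotation through $\varphi$ by $\operatorname{diag}(e^{r/2},e^{-r/2})$ and integrating against $\sinh r\,dr$ over $r>0$. Put $s=\sin\varphi\cosh r$. Then $R^2=\cos^2\varphi+s^2+y^2$, and
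$$O(\gamma)(p)\doteq\frac\lambda{\sin\varphi}\iint_{s>\sin\varphi}\Big(F(\lambda R)-\frac{\cos\varphi}RF'(\lambda R)\Big)\,ds\,dy.$$

Use polar coordinates in the $(s,y)$-plane, so that $ds\,dy=R\,dR\,d\omega$. The ray through $(\sin\varphi,\sinh v)$ enters the region of integration at $R=\cosh v$. Its radial integral and its angular measure are
$$\frac{e^{-\lambda\cosh v}}{\lambda^2}\Big(1+\frac{\cos\varphi}{\cosh v}\Big)\qquad\text{and}\qquad d\omega=\frac{\sin\varphi\cosh v}{\cosh^2v-\cos^2\varphi}\,dv.$$
Multiplying them and integrating over $v$ gives $O(\gamma)(p)\doteq J(\rho,\varphi)$.

## References

[AC] J. Arthur and L. Clozel, *Simple algebras, base change, and the advanced theory of the trace formula*, Ann. of Math. Stud. 120, 1989.

[AG08] A. Aizenbud and D. Gourevitch, Schwartz functions on Nash manifolds, *Int. Math. Res. Not.* (2008), rnm155.

[AG09] A. Aizenbud and D. Gourevitch, Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet–Rallis's theorem, *Duke Math. J.* 149 (2009).

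[AG13] A. Aizenbud and D. Gourevitch, Smooth transfer of Kloosterman integrals (the Archimedean case), *Amer. J. Math.* 135 (2013).

[Bou] A. Bouaziz, Intégrales orbitales sur les algèbres de Lie réductives, *Invent. Math.* 115 (1994).

[CL] P.-H. Chaudouard and H. Li, Une formule des traces pour les espaces symétriques. Le cas de Guo–Jacquet, arXiv:2602.06617.

[CZ] C. Zhang, On the smooth transfer for Guo–Jacquet relative trace formulae, *Compos. Math.* 151 (2015).

[FMW] B. Feigon, K. Martin and D. Whitehouse, Periods and nonvanishing of central $L$-values for $\mathrm{GL}(2n)$, *Israel J. Math.* 225 (2018).

[Ge] Y. Ge, Multiplicity one and van Dijk's conjecture for connected complex symmetric spaces, arXiv:2610.14540.

[Guo] J. Guo, On a generalization of a result of Waldspurger, *Canad. J. Math.* 48 (1996).

[Jac] H. Jacquet, Sur un résultat de Waldspurger, *Ann. Sci. École Norm. Sup.* 19 (1986).

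[JR] H. Jacquet and S. Rallis, Uniqueness of linear periods, *Compos. Math.* 102 (1996).

[LS] T. Levasseur and J. T. Stafford, Invariant differential operators on the tangent space of some symmetric spaces, *Ann. Inst. Fourier* 49 (1999).

[LXY] Y. Li, J. Xiao and J. Yu, Regularity of complex symmetric pairs, arXiv:2608.18928v2.

[MSY1] A. Mihatsch, S. Sankaran and T. Yang, Gaussian test functions and Jacquet–Rallis transfer, arXiv:2508.12598.

[MSY2] A. Mihatsch, S. Sankaran and T. Yang, Jacquet–Rallis transfer for GL(2), arXiv:2609.13119.

[Sek] J. Sekiguchi, Invariant spherical hyperfunctions on the tangent space of a symmetric space, *Adv. Stud. Pure Math.* 6 (1985).

[Wal] J.-L. Waldspurger, Le lemme fondamental implique le transfert, *Compos. Math.* 105 (1997).

[WZ14] W. Zhang, Fourier transform and the global Gan–Gross–Prasad conjecture for unitary groups, *Ann. of Math.* 180 (2014).

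[WZ21] W. Zhang, Weil representation and arithmetic fundamental lemma, *Ann. of Math.* 193 (2021).

[Xue] H. Xue, On the global Gan–Gross–Prasad conjecture for unitary groups: approximating smooth transfer of Jacquet–Rallis, *J. Reine Angew. Math.* 756 (2019).
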